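\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ee}{\mathbf{e}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\title[Global rigidity without Anosov elements]{Global rigidity of abelian actions by toral automorphisms without Anosov elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
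We prove that every topological conjugacy between a smooth $\Z^k$ action and a hyperbolic affine action on a torus without rank-one factors is a smooth diffeomorphism. The smooth action is not assumed to contain an Anosov element, and no modulus of continuity is assumed for the conjugacy.
\end{abstract}

\maketitle

\section{Introduction}

Let $\rho$ be an action of $\Z^k$ on $\T^N=\R^N/\Z^N$ by affine automorphisms. We call $\rho$ \emph{hyperbolic} if the linear part of some $\rho(n)$ has no eigenvalue of modulus one. We say that $\rho$ has a \emph{rank-one factor} if a finite index subgroup of $\Z^k$ acts on a nontrivial quotient torus with cyclic linear part. Suppose that $\rho$ is hyperbolic and has no rank-one factor. The global rigidity theorem says that a smooth action is smoothly conjugate to $\rho$ provided that it is topologically conjugate to $\rho$ and contains an Anosov diffeomorphism. In this paper we remove the second condition. Throughout, smooth means $C^\infty$.

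\begin{theorem}\label{main}
Let $\rho$ be a hyperbolic affine action of $\Z^k$ on $\T^N$ without rank-one factors. Let $\alpha$ be a smooth action of $\Z^k$ on a closed manifold $M$, and let $h:M\to\T^N$ be a homeomorphism such that $h\circ\alpha(n)=\rho(n)\circ h$ for all $n$. Then $h$ is a smooth diffeomorphism.
\end{theorem}

In other words, the standard smooth structure is the only one on the topological manifold $\T^N$ for which $\rho$ is smooth. The rank may be as small as two, and $\rho$ may be reducible, have Jordan blocks, and have resonant or proportional Lyapunov exponents. The conclusion passes to any group of affine maps that contains such an abelian subgroup.

The statement fails for $k=1$, where a smooth diffeomorphism conjugate to a hyperbolic automorphism may even have a neutral fixed point \cite{Ka}. It also fails for semiconjugacies, by the blow-up construction of Katok and Lewis \cite{KL}.

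The first consequence is a global rigidity theorem all of whose hypotheses are topological.

\begin{corollary}\label{topanosov}
Let $\alpha$ be a smooth action of $\Z^k$ on $\T^N$ whose induced linear action has no rank-one factor. If some $\alpha(n)$ is expansive and has the shadowing property, then $\alpha$ is smoothly conjugate to an affine action.
\end{corollary}

The second concerns a single diffeomorphism, which need not be Anosov.

\begin{corollary}\label{centralizer}
Let $f$ be a smooth diffeomorphism topologically conjugate to a hyperbolic toral automorphism with irreducible characteristic polynomial. Then either the conjugacy is smooth, or the powers of $f$ have finite index in its smooth centralizer.
\end{corollary}

Our proof uses both that the model is a torus and that it is hyperbolic, and it leaves the following open.

\begin{problem}
Does Theorem \ref{main} hold on nilmanifolds? Does it hold for actions on tori without rank-one factors that are not hyperbolic?
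\end{problem}

By the theorems of Franks \cite{Fr} and Manning \cite{Ma}, an abelian action on a torus with an Anosov element is conjugate to an affine action by a bi-H\"older homeomorphism. Rodriguez Hertz \cite{RH} proved that this conjugacy is differentiable for a class of actions of large rank. Fisher, Kalinin and Spatzier \cite{FKS} proved smoothness without rank-one factors, assuming an Anosov element in every Weyl chamber. Rodriguez Hertz and Wang \cite{RHW} then showed that one Anosov element suffices. These proofs start from uniformly contracted foliations with smooth leaves and from the H\"older continuity of $h^{-1}$. In \cite{FKS,RHW} the latter is what makes $\alpha$ exponentially mixing. Neither tool is available in Theorem \ref{main}. Moreover, even a bi-H\"older conjugacy does not carry the Anosov property from one diffeomorphism to another, as Gogolev \cite{Go} showed.

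Actions without Anosov elements have been studied by means of Pesin theory. For actions on tori with Cartan homotopy data, Kalinin and Katok \cite{KK} found an absolutely continuous invariant measure. Katok and Rodriguez Hertz \cite{KRH1,KRH2} showed that the action is measurably isomorphic to the linear one, by a map that is smooth in the sense of Whitney on sets of large measure. These results describe typical points of one measure. To obtain uniform hyperbolicity we need to control \emph{every} invariant measure. The measures of zero entropy have not been classified; this is the toral form of Furstenberg's problem. We compute enough of their Lyapunov exponents without classifying them, deduce that $\alpha$ has an Anosov element, and then apply \cite{RHW}.

Several ingredients have earlier sources. The use of the Pinsker algebra in Section \ref{pesin} goes back to Katok and Spatzier \cite{KSp}, and the identification of leafwise volume with Lebesgue measure follows the pattern of \cite{KK}. The second moment estimate in Section \ref{spread} is in the spirit of Host \cite{Ho}. Passing from exponents of all measures to uniform estimates is the method of \cite[Section 3]{RH}. The last step of Section \ref{single} is close to the argument of DeWitt and Gogolev \cite{DG} for H\"older cocycles with constant periodic data.

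Section \ref{defs} contains the definitions and the two statements from which Theorem \ref{main} follows. Section \ref{single} deals with a single diffeomorphism and can be read independently of the rest. Sections \ref{pesin} and \ref{spread} contain the higher rank arguments. Section \ref{final} combines them, and a reader who wants the outline first may start there.

\section{Definitions and main statements}\label{defs}

\subsection{Definitions}

\subsubsection{The two smooth structures}
We use $h$ to identify $M$ with $\T^N$ as a topological space. Thus $\alpha(n)$ and $\rho(n)$ are the same homeomorphism, and it is smooth for two structures. Fix a Riemannian metric on $M$. Derivatives, differential forms, the distance $d$, diameters, areas, Pesin manifolds and Lyapunov exponents of measures refer to $M$. Sums $x+v$, norms $|v|$ and the Lebesgue measure $\mu$ refer to $\T^N$. The same conventions apply on the universal cover $\R^N$.

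\subsubsection{The linear action}
In Section \ref{final} we reduce Theorem \ref{main} to a linear action $\rho:\Z^2\to\mathrm{GL}(N,\Z)$ whose joint eigenvalues $\zeta:\Z^2\to\C^*$ satisfy the following conditions.
\begin{enumerate}[({A}1)]
\item Each $\zeta$ is injective.
\item No $\log|\zeta|$ vanishes identically.
\item The closure $\Theta$ of the set of tuples $(\zeta(n)/|\zeta(n)|)_\zeta$, $n\in\Z^2$, is a connected torus.
\end{enumerate}
We assume this in the rest of this section and in Sections \ref{pesin} and \ref{spread}.

The \emph{exponents} of $\rho$ are the functionals $\log|\zeta|$, extended linearly to $\R^2$. A \emph{ray} is the set of positive multiples of a nonzero functional $\chi$, and we denote it by $\chi$ as well. Its \emph{wall} is the line $\ker\chi$. Let $E^\chi\subset\R^N$ be the sum of the generalized eigenspaces whose exponents lie on the ray $\chi$. Let $d_\chi=\dim E^\chi$, and let $\Sigma_\chi$ be the sum of these exponents with multiplicity. By (A2), $\R^N=\bigoplus E^\chi$. For $a\in\R^2$ put
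\[
E^s_a=\bigoplus_{\chi(a)<0}E^\chi,\qquad u(a)=\sum_{\chi(a)>0}d_\chi,\qquad \En(a)=\sum_{\chi(a)>0}\Sigma_\chi(a).
\]
For $n\in\Z^2$, $\En(n)$ is the entropy of $\rho(n)$ with respect to $\mu$. A \emph{subtorus} will always mean a closed connected $\rho$-invariant subgroup $T$, possibly trivial, and $\ft$ will denote its Lie algebra.

\begin{lemma}\label{rank}
If $T_1\subsetneq T_2$ are subtori, the exponents of $\rho$ on $\ft_2/\ft_1$ are not all proportional. Consequently, for every subtorus $T$ and every $a\neq0$, the space $E^s_a\cap\ft$ projects to a dense subgroup of $T$.
\end{lemma}

\begin{proof}
If the exponents were all proportional, they would be bounded on an infinite subset of $\Z^2$. On this subset the characteristic polynomials of $\rho(n)$ on $\ft_2/\ft_1$ have bounded integer coefficients. Hence only finitely many eigenvalues occur, contrary to (A1).

Now let $T_1$ be the closure of the projection of $E^s_a\cap\ft$. The exponents on $\ft/\ft_1$ are nonnegative at $a$ and add up to zero, so they all vanish at $a$. By the first part, $T_1=T$.
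\end{proof}

\subsubsection{Exponents of invariant measures}
Measures are Borel probabilities, and ergodic means invariant and ergodic under the whole action. For $0\le j\le N$ put
\[
G_j(n,x)=\log\|{\wedge^j}D_x\alpha(n)\|.
\]
This is a subadditive cocycle, and $|G_j(n,x)-G_j(n',x)|\le L|n-n'|$ for some constant $L$.

An ergodic measure $\nu$ has $N$ Lyapunov exponents, counted with multiplicity. They are linear functionals on $\R^2$ \cite[Theorem 2.4]{BRH}, and some of them may be zero. Let $d_\chi(\nu)$ be the number of those on the ray $\chi$ and $\Sigma_\chi(\nu)$ their sum. Let $\Lambda_j(\nu,a)$ be the sum of the $j$ largest values of the exponents at $a$. Then
\[
\En_\nu(a)=\max_j\Lambda_j(\nu,a)
\]
is the sum of the positive values. For a general invariant measure, $\Lambda_j$ is the average over its ergodic components. Writing $[a]\in\Z^2$ for the coordinatewise integer part of $a$, we have
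\begin{equation}\label{Lambda}
\Lambda_j(\nu,a)=\lim_{q\to\infty}\frac1q\int G_j([qa],x)\,d\nu(x).
\end{equation}

\subsection{Main statements}
Theorem \ref{main} is deduced from the next two results.

\begin{theorem}\label{measures}
Under {\rm(A1)--(A3)}, every ergodic measure $\nu$ satisfies $d_\chi(\nu)=d_\chi$ for all $\chi$, and $\En_\nu=\En$.
\end{theorem}

\begin{theorem}\label{criterion}
Let $f$ be a smooth diffeomorphism that is topologically conjugate to a hyperbolic automorphism $A$ of $\T^N$ with unstable dimension $u$ and entropy $\En$. Suppose that every ergodic $f$-invariant measure has $u$ positive Lyapunov exponents with sum $\En$ and $N-u$ negative ones with sum $-\En$. Then $f$ is Anosov.
\end{theorem}

\section{Hyperbolicity of a single diffeomorphism}\label{single}

In this section $f$ is a smooth diffeomorphism of $M$ which, under the identification of $M$ with $\T^N$, is a hyperbolic automorphism $A$. Write $\R^N=E^u\oplus E^s$, $u=\dim E^u$ and $\En=\log|\det A|_{E^u}|$. Choose a norm $|v|=\max(|v^u|,|v^s|)$ in which $A|_{E^s}$ and $A^{-1}|_{E^u}$ have norm at most $\theta<1$. Let $B^u(r)$ and $B^s(r)$ be the closed balls of radius $r$ in $E^u$ and $E^s$. We assume throughout that
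\begin{equation}\label{star}
\text{$\mu$ has exactly $u$ positive exponents for $f$, and their sum is $\En$.}
\end{equation}

\begin{lemma}\label{leaf}
There are a coset $\LL$ of $E^u$ in $\R^N$ and $c>0$ with the following properties.
\begin{enumerate}[a)]
\item $\LL$ is a smooth submanifold for the structure of $M$. On each compact subset of $\LL$, area is bounded by a constant times Lebesgue measure.
\item For every $n\ge0$ and Lebesgue almost every $w\in A^n\LL$,
\[
\liminf_{m\to\infty}e^{cm}\diam\bigl(w+A^{-m}B^u(1)\bigr)<\infty.
\]
\item For every $\delta>0$ there is a compact set $\Omega_\delta\subset\LL$ such that $\Omega_\delta+B^s(\delta)+\Z^N=\R^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Compact subsets of the Pesin unstable manifold of a $\mu$-typical point $x$ are contracted by $f^{-1}$, so the lift of this manifold lies in $x+E^u$. It has dimension $u$, so it is open in $x+E^u$ by invariance of domain. The radius of the largest ball around $x$ contained in it grows by a factor of at least $\theta^{-1}$ under $f$. By Poincar\'e recurrence this radius is infinite almost everywhere. Thus the Pesin manifolds are the linear leaves.

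By \eqref{star}, $\mu$ satisfies Pesin's entropy formula. By \cite[Theorem A and Corollary 6.1.4]{LY}, its conditional measures on unstable manifolds have positive continuous densities with respect to area. These conditional measures are also Lebesgue measure on the leaves. This gives a) for almost every leaf.

There is $c>0$ such that for almost every $p$ and all $m\ge0$ we have $\diam f^{-m}(p+B^u(1))\le C(p)e^{-cm}$. For almost every $w$, the sequence $C(A^mw)$ has a bounded subsequence. By Fubini's theorem, b) holds for almost every leaf. Finally, c) holds because every unstable leaf is dense in $\T^N$.
\end{proof}

Next we introduce some differential forms. Given $\delta\in(0,1]$, choose a map $g:\R^N\to\R^N$ that commutes with integer translations, is smooth from the structure of $M$ to the standard one, and satisfies $|g(x)-x|\le\delta/4$. Choose a smooth $u$-form $\omega$ on $E^u$ supported in $B^u(\delta/2)$ with integral one. For $p\in\R^N$ put
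\[
\beta_p=(g^u-p^u)^*\omega .
\]
These forms are bounded uniformly in $p$. Suppose that $p\in A^n\LL+\Z^N$. The map $g^u-p^u$ from the smooth manifold $p+E^u$ to $E^u$ is proper and has degree one. Hence
\begin{equation}\label{degree}
\int_{p+E^u}\beta_p=1,
\end{equation}
and the integrand is supported in $p+B^u(\delta)$.

\begin{lemma}\label{lower}
For every $\delta\in(0,1]$ there is $c_\delta>0$ such that for all $z\in\R^N$ and $n\ge0$ there is $y\in\R^N$ with
\[
|A^i(y-z)|\le\delta\quad(0\le i\le n),\qquad \|{\wedge^u}D_yf^n\|\ge c_\delta e^{n\En}.
\]
Consequently, for every $f$-invariant measure, the average of the sum of the $u$ largest exponents is at least $\En$.
\end{lemma}

\begin{proof}
Take $y_0\in\Omega_\delta+\Z^N$ with $y_0-z\in B^s(\delta)$. The disc $y_0+A^{-n}B^u(\delta)$ has area at most $C_\delta e^{-n\En}$ by Lemma \ref{leaf} a). Its image under $f^n$ is $A^ny_0+B^u(\delta)$, whose area is bounded below by \eqref{degree}. So some point $y$ of the disc has the required properties.

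For the last assertion, fix $l$ and put $\phi=\log\|{\wedge^u}Df^l\|$. Taking $n=ql$, we get
\[
ql\En+\log c_\delta\le\sum_{i<q}\phi(f^{il}y)\le\sum_{i<q}\phi(f^{il}z)+q\sup_{|x-x'|\le\delta}|\phi(x)-\phi(x')|.
\]
Integrate over $z$ and divide by $ql$. Then let $q\to\infty$, $\delta\to0$ and $l\to\infty$, in this order.
\end{proof}

From now on we assume the hypotheses of Theorem \ref{criterion}. They imply \eqref{star} for $f$ and for $f^{-1}$. Replacing $f$ by $f^2$, we may assume that $A$ preserves the orientations of $E^u$ and $E^s$. By Schreiber's theorem \cite{Sc}, the exponential growth rate of $\max_x\|{\wedge^j}D_xf^n\|$ is the supremum, over ergodic measures, of the sum of the $j$ largest exponents. The supremum is attained, because the average of this sum is an upper semicontinuous function of the measure. So there is $\kappa\in(0,\En)$ such that, for all $\epsilon>0$ and $n\ge0$,
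\begin{equation}\label{upper}
\|{\wedge^u}Df^n\|\le C_\epsilon e^{n(\En+\epsilon)},\qquad
\|{\wedge^{u\pm1}}Df^n\|\le Ce^{n(\En-\kappa)}.
\end{equation}
The same bounds hold for $f^{-1}$, with $N-u$ in place of $u$. The next lemma shows that the inverse of the conjugacy is H\"older continuous.

\begin{lemma}\label{holder}
If $z'-z\in A^{-n}B^u(1)+A^nB^s(1)$, then $d(z,z')\le Ce^{-\kappa n/2}$.
\end{lemma}

\begin{proof}
Take $\delta=1$ in the definition of $\beta_p$, and put $R=\max(2,\|A\|)$.

\emph{Step 1: primitives.} We claim that there is $R_1\ge1$ with the following property. If $p'\in p+B^u(R)$, then each of
\[
\beta_{p'}-\beta_p\qquad\text{and}\qquad f^*\beta_{Ap}-\beta_p
\]
equals $d\gamma$ for a smooth $(u-1)$-form $\gamma$ that is supported in $\{x:|x^u-p^u|\le R_1\}$ and bounded independently of $p$ and $p'$.

Indeed, $f^*\beta_{Ap}$ is the pullback of $A^*\omega$ by $A^{-1}g^u\circ f-p^u$. The form $A^*\omega-\omega$ on $E^u$ has integral zero, so it has a compactly supported primitive. The three maps $g^u-p^u$, $g^u-p'^u$ and $A^{-1}g^u\circ f-p^u$ have uniformly bounded derivatives and stay within bounded distance of $x\mapsto x^u-p^u$. The claim follows from the homotopy formula, applied to the straight line homotopies between them.

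\emph{Step 2: small unstable discs near every point.} Given $z$ and $n$, choose $y\in\Omega_1+\Z^N$ with $y-A^{-n}z\in B^s(1)$, and put
\[
U_n(z)=A^ny+A^{-n}B^u(R).
\]
We show that $\diam U_n(z)\le Ce^{-\kappa n/2}$, with $C$ independent of $z$ and $n$.

Let $w\in U_n(z)$ and $m\ge n$. The disc $w+A^{-m}B^u(R_1)$ is the image under $f^n$ of a subset of Lebesgue measure $O(e^{-(m+n)\En})$ which lies, up to an integer translation, in a fixed compact part of $\LL$. By \eqref{upper} with $\epsilon=\kappa/2$,
\begin{equation}\label{areabound}
\area\bigl(w+A^{-m}B^u(R_1)\bigr)\le Ce^{\kappa n/2-m\En}.
\end{equation}
Let $\phi$ be a smooth function on $M$ with $\|d\phi\|\le1$, and put
\[
I_m(w)=\int_{w+E^u}\phi\;(f^m)^*\beta_{A^mw}.
\]
Apply Step 1 with $p=A^mw$. By Stokes' theorem, \eqref{upper} and \eqref{areabound},
\[
|I_{m+1}(w)-I_m(w)|=\Bigl|\int_{w+E^u}d\phi\wedge(f^m)^*\gamma\Bigr|
\le Ce^{m(\En-\kappa)}e^{\kappa n/2-m\En}=Ce^{\kappa n/2-\kappa m}.
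\]
In the same way, $|I_n(w)-I_n(A^ny)|\le Ce^{-\kappa n/2}$. Hence $\lim_mI_m(w)$ exists and is within $Ce^{-\kappa n/2}$ of $I_n(A^ny)$.

On the other hand, \eqref{degree}, \eqref{upper} and \eqref{areabound} give, for every $\epsilon>0$,
\[
|I_m(w)-\phi(w)|\le C_{n,\epsilon}\,e^{\epsilon m}\diam\bigl(w+A^{-m}B^u(1)\bigr).
\]
Take $\epsilon<c$. By Lemma \ref{leaf} b), the limit of $I_m(w)$ is $\phi(w)$ for almost every $w\in U_n(z)$. By continuity, the oscillation of $\phi$ on $U_n(z)$ is at most $Ce^{-\kappa n/2}$. As $\phi$ is arbitrary, this bounds the diameter.

\emph{Step 3: chaining.} We have $U_n(z)=z+A^nv+A^{-n}B^u(R)$ for some $v\in B^s(1)$. Step 2 applied to $f^{-1}$ gives discs
\[
S_n(z)=z+A^{-n}v'+A^nB^s(R),\qquad v'\in B^u(1),
\]
which also have diameter at most $Ce^{-\kappa n/2}$. By the choice of $R$, $U_n(z)$ meets $S_n(z)$, and $S_n(z)$ meets $U_{n+1}(z)$. These discs converge to $z$. Summing their diameters, we find that $U_n(z)\cup S_n(z)$ lies within distance $Ce^{-\kappa n/2}$ of $z$. For $z'$ as in the statement, $U_n(z)$ meets $S_n(z')$, and the lemma follows.
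\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
The function $x\mapsto\|{\wedge^u}D_xf^n\|$ on $M$ has Lipschitz constant at most $e^{L'n}$ for some $L'$. Fix an integer $K>2L'/\kappa$. Given $x$ and $n$, apply Lemma \ref{lower} with $\delta=1$ to the point $A^{-Kn}x$ and the time $(2K+1)n$. Let $y$ be the resulting point and put $x'=A^{Kn}y$. By Lemma \ref{holder}, $d(x,x')\le Ce^{-\kappa Kn/2}$.

Use \eqref{upper} with $\epsilon=\kappa/(4K)$ on the first $Kn$ and the last $Kn$ iterates of $y$. This gives $\|{\wedge^u}D_{x'}f^n\|\ge c'e^{n(\En-\kappa/2)}$. By the choice of $K$, replacing $x'$ by $x$ changes the left side by a bounded amount. So for all large $n$ and all $x$,
\[
\|{\wedge^u}D_xf^n\|\ge\tfrac12c'e^{n(\En-\kappa/2)}.
\]
Together with \eqref{upper}, this shows that the $u$th singular value of $D_xf^n$ is at least $c''e^{\kappa n/2}$ and that the next one is at most $C''e^{-\kappa n/2}$.

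By \cite[Theorem A]{BG}, such a uniform exponential gap gives a dominated splitting $TM=F_1\oplus F_2$ with $\dim F_1=u$. The angle between the two bundles is bounded below. Hence the conorm of $Df^n|_{F_1}$ and the norm of $Df^n|_{F_2}$ are comparable to these two singular values. So $F_1$ is uniformly expanded and $F_2$ is uniformly contracted.
\end{proof}

\section{Pesin manifolds in linear coordinates}\label{pesin}

We return to $\Z^2$ actions. Fix an ergodic measure $\nu$ and a ray $\chi$ with $d_\chi(\nu)>0$. On an invariant set of full measure, whose points we call \emph{regular}, there is a measurable family of coarse Lyapunov manifolds $W^\chi(x)$ \cite[Section 4]{BRH}. We shrink the regular set by null sets when convenient. Topological notions in $W^\chi(x)$ refer to its manifold topology. We use two standard properties.

\begin{enumerate}[({P}1)]
\item $W^\chi(x)$ is a connected injectively immersed manifold of dimension $d_\chi(\nu)$, tangent at $x$ to the sum of the Oseledets spaces of the ray. We have $\alpha(n)W^\chi(x)=W^\chi(\alpha(n)x)$, and $W^\chi(y)=W^\chi(x)$ if $y\in W^\chi(x)$ is regular. If $\chi(n)<0$, the iterates of $\alpha(n)$ contract each compact subset of $W^\chi(x)$ exponentially.
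\item If $\chi(n)<0$, then $G_j(ln,y)/l\to\Lambda_j(\nu,n)$ as $l\to\infty$, uniformly for $y$ in compact subsets of $W^\chi(x)$.
\end{enumerate}

Property (P2) is the invariance of exponents along stable manifolds; see \cite[Theorem 4.1]{Ru}. In Lyapunov charts along the orbit of $x$, the derivatives along the orbits of $x$ and $y$ differ by exponentially small terms, uniformly in $y$. A cone around the top Oseledets space of $\wedge^jD\alpha(n)$ then gives the uniform convergence.

By (P1), loops in $W^\chi(x)$ are null-homotopic in $M$, so the leaf lifts to $\R^N$. Define $\iota_x:W^\chi(x)\to\R^N$ by $\iota_x(y)=\tilde y-\tilde x$ on such a lift, and let $K(x)$ be its image. The map $\iota_x$ is continuous and injective, and
\begin{equation}\label{equiv}
\iota_{\alpha(n)x}\circ\alpha(n)=\rho(n)\circ\iota_x .
\end{equation}
Every vector in $K(x)$ is contracted by every $\rho(n)$ with $\chi(n)<0$. Hence $K(x)\subset E^\chi$. By invariance of domain,
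\begin{equation}\label{dim}
d_\chi(\nu)\le d_\chi,\quad\text{and $K(x)$ is open in $E^\chi$ if equality holds.}
\end{equation}
In particular every nonzero exponent of $\nu$ lies on a ray of $\rho$. When $d_\chi(\nu)=0$ we put $K(x)=\{0\}$.

Fix $a\in\ker\chi\setminus\{0\}$. Let $W^s_a(x)$ be the set of points $y$ such that $d(\alpha([ta])x,\alpha([ta])y)$ tends to zero exponentially as $t\to+\infty$. These are the stable manifolds of the element $a$ in the suspension of $\alpha$. The suspension is a smooth $\R^2$ action on the closed manifold $(M\times\R^2)/\Z^2$, and it preserves the ergodic measure induced by $\nu$.

\begin{lemma}\label{holonomy}
Each leaf $W^\chi(x)$ carries a measure $\vol_x$ with positive continuous density. Up to constant factors, these measures depend only on the leaf and are permuted by the action. If $x,x'$ are regular and $x'\in W^s_a(x)$, there is a diffeomorphism $\pi:W^\chi(x)\to W^\chi(x')$ such that
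\[
\pi(x)=x',\qquad \iota_{x'}\circ\pi=\iota_x,\qquad \pi_*\vol_x=\mathrm{const}\cdot\vol_{x'} .
\]
\end{lemma}

\begin{proof}
Choose $b\in\R^2$ very close to $a$, with $\chi(b)<0$, that acts ergodically in the suspension \cite{PS}. The exponents that are negative at $b$ fall into two groups. Those negative at $a$ we call fast. Those on the ray $\chi$ we call slow; their values at $b$ are $O(|a-b|)$.

Apply the normal form theorem of Kalinin and Sadovskaya \cite[Theorem 2.5]{KS} to the element $b$, and restrict to a typical fiber $M$ of the suspension. It gives measurable global coordinates on the stable manifolds $W^s_b(x)$. In these coordinates the element $b$, each $\alpha(n)$, and the changes of base point within a leaf are sub-resonance polynomial maps, composed with a translation in the last case. Such maps are block triangular with constant diagonal blocks. So they preserve the partition into affine subspaces parallel to the fast directions, and they induce maps with constant Jacobian on the quotient space $Q$.

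Each fast subspace is contracted by $b$ at the fast rates. The Lipschitz constant of the element $t(a-b)$ is $O(e^{Lt|a-b|})$. It follows that compact subsets of fast subspaces are also contracted along $a$, and that the fast subspace through $x$ is $W^s_a(x)$.

The projection $W^\chi(x)\to Q$ is equivariant and is a local diffeomorphism at $x$. Iterating $b$ brings any compact subset of either space into the neighborhood where this holds, because the orbit of $x$ returns to a set on which the size of that neighborhood is bounded below. So the projection is a global diffeomorphism. Let $\vol_x$ be the pullback of Lebesgue measure on $Q$.

If $x'\in W^s_a(x)$, both leaves lie in $W^s_b(x)$, and we let $\pi$ be the identification through $Q$. Lift $W^s_b(x)$ to $\R^N$. The points $y$ and $\pi(y)$ lie in one fast subspace, so they differ by a vector of $E^s_a$. The same is true of $x$ and $x'$. Thus $\iota_{x'}(\pi(y))-\iota_x(y)\in E^s_a\cap E^\chi=\{0\}$.
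\end{proof}

\begin{lemma}\label{pinsker}
Suppose that $\nu$ is invariant under translations by a subtorus $T$. Let $\Phi$ be a measurable map from the regular set to a standard Borel space such that $\Phi(x')=\Phi(x)$ whenever $x'\in W^s_a(x)$. Then $\Phi$ is Haar almost everywhere constant on almost every coset of $T$.
\end{lemma}

\begin{proof}
By \cite[Theorem B]{LY}, for any invariant measure of a $C^2$ diffeomorphism, the $\sigma$-algebra of sets saturated by Pesin stable manifolds coincides mod $0$ with the Pinsker algebra. Apply this to the element $a$ in the suspension of $\alpha$ and in the suspension of $\rho$. The two measure preserving systems are the same, and so are their Pinsker algebras. Hence $\Phi$ is, mod $0$, constant on cosets of $E^s_a$. It is therefore almost invariant under translations by $E^s_a\cap\ft$, which preserve $\nu$. These are dense in $T$ by Lemma \ref{rank}.
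\end{proof}

Let $O_r(x)$ be the connected component of $x$ in $\{y\in W^\chi(x):|\iota_x(y)|<r\}$. Since $\iota_x$ is injective, $O_r(x)$ is relatively compact for small $r$. Choose $n$ with $\|\rho(-n)|_{E^\chi}\|\le1/2$. By \eqref{equiv}, the supremum of the radii with this property at least doubles under $\alpha(n)$. By recurrence it is infinite almost everywhere. So
\[
C_r(x)=\iota_x\bigl(\overline{O_r(x)}\bigr)
\]
is a compact connected set containing $0$, and $K(x)=\bigcup_{r\in\mathbb N}C_r(x)$.

Suppose that $\nu$ is $T$-invariant. We call the ray $\chi$ \emph{vertical} if $K(x)\subset\ft$ almost everywhere, and \emph{transverse} otherwise. By ergodicity, in the second case $K(x)\not\subset\ft$ almost everywhere.

\begin{proposition}\label{vertical}
Let $\nu$ be ergodic and invariant under a subtorus $T$.
\begin{enumerate}[a)]
\item For each $r$, the set $C_r(x)$ is Haar almost everywhere constant on almost every coset of $T$.
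\item If $\chi$ is vertical and $\chi(n)>0$, then
\[
\Sigma_\chi(\nu)(n)\le\log\bigl|\det\rho(n)|_{E^\chi\cap\ft}\bigr|,
\]
with equality if and only if $d_\chi(\nu)=\dim(E^\chi\cap\ft)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part a) follows from Lemmas \ref{holonomy} and \ref{pinsker}. Part b) is clear if $d_\chi(\nu)=0$, so assume that $d_\chi(\nu)>0$.

Fix a typical coset, and let $K\subset\ft$ be the almost sure value of $K(x)$ on it. Given any $v\in K$, we can choose $x$ in the coset such that both $x$ and $x+v$ are typical. These two points lie on the same leaf, so
\[
K=K(x+v)=K(x)-v=K-v.
\]
Thus $K$ is a path connected subgroup of $\R^N$, and hence a linear subspace \cite{Ya}. The map $\iota_x$ is a continuous bijection from a manifold onto $K$. By Baire's theorem and invariance of domain, $\dim K=d_\chi(\nu)$ and $\iota_x$ is a homeomorphism.

Let $m_x$ be the Radon measure $(\iota_x)_*\vol_x$, normalized to give mass one to the unit ball. By Lemmas \ref{holonomy} and \ref{pinsker}, it is also almost everywhere constant on the coset. Comparing $x$ with $x+v$ as before, we see that every translation of $K$ multiplies $m_x$ by a constant. So $m_x$ is a multiple of $e^{\ell_x(v)}dv$ for a linear functional $\ell_x$ on $K$. By \eqref{equiv}, $\ell_{\alpha(n)x}=\ell_x\circ\rho(n)^{-1}$. Hence $\|\ell_{\alpha(ln)x}\|\to0$ as $l\to\infty$ when $\chi(n)>0$, and recurrence gives $\ell_x=0$.

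We have shown that $\iota_x$ pulls Lebesgue measure on $K(x)$ back to a measure with positive continuous density. Let $\varrho(x)$ be the value of this density at $x$. Then \eqref{equiv} gives
\[
\bigl|\det D_x\alpha(ln)|_{T_xW^\chi(x)}\bigr|\,\frac{\varrho(\alpha(ln)x)}{\varrho(x)}=\bigl|\det\rho(ln)|_{K(x)}\bigr|.
\]
Let $l\to\infty$ along times at which $\log\varrho$ is bounded. We find that $\Sigma_\chi(\nu)(n)$ is the growth rate of the right side. This rate is at most the sum of the $d_\chi(\nu)$ largest exponents of $\rho(n)$ on $E^\chi\cap\ft$, and it equals that sum when $K(x)=E^\chi\cap\ft$. All these exponents are positive, so b) follows.
\end{proof}

\section{Spreading a measure along a wall}\label{spread}

For a transverse ray $\chi$, we move $\nu$ along $W^\chi$ and average along the wall. This produces a measure with more translation invariance, without decreasing the growth rates along the wall.

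\begin{proposition}\label{move}
Let $\nu$ be ergodic and invariant under a subtorus $T$. Let $\chi$ be a transverse ray and $a\in\ker\chi\setminus\{0\}$. Then there are a subtorus $T'\supsetneq T$ and a measure $\nu'$, invariant under both $\Z^2$ and $T'$, such that
\[
\Lambda_j(\nu,a)\le\Lambda_j(\nu',a)\qquad\text{for all }j.
\]
\end{proposition}

We begin with some notation. Fix $b\in\R^2$ with $\chi(b)=1$, and write $n=s(n)a+\chi(n)b$. Take the Jordan decomposition $\rho(n)=\rho_0(n)e^{Y(n)}$, where $\rho_0$ is semisimple, $Y(n)$ is nilpotent and linear in $n$, and all these matrices commute. Extend $Y$ linearly to $\R^2$ and put $X=Y(a)$. On the space $\bar E=(E^\chi+\ft)/\ft$ we have
\begin{equation}\label{jordan}
\rho(n)=\rho'(n)\,e^{s(n)X},\qquad \rho'(n)=\rho_0(n)e^{\chi(n)Y(b)},
\end{equation}
and $\rho'(n)$ is bounded when $\chi(n)$ is bounded.

For an interval $J$, a number $D\ge1$ and a function $\phi$ on $\Z^2$, put
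\[
\langle\phi\rangle_{J,D}=\frac1{|J|D}\int_J\int_D^{2D}\phi([sa+tb])\,dt\,ds .
\]
If $|\phi|\le1$ and $n_0\in\Z^2$, then
\begin{equation}\label{folner}
\bigl|\langle\phi(\cdot+n_0)\rangle_{J,D}-\langle\phi\rangle_{J,D}\bigr|\le\frac{2|s(n_0)|}{|J|}+\frac{2|\chi(n_0)|}{D}.
\end{equation}
We write $\ee(t)=e^{2\pi it}$.

\begin{lemma}\label{osc}
Let $m$ be a real linear functional on $\bar E$, and let $w\in\bar E$ satisfy $Xw=0$. If $F(n)=m(\rho(n)w)$ is not identically zero, then
\[
\lim_{D\to\infty}\ \limsup_{|J|\to\infty}\ \bigl|\langle\ee(F)\rangle_{J,D}\bigr|=0 .
\]
\end{lemma}

\begin{proof}
By \eqref{jordan}, $F(n)=\sum_ip_i(\chi(n))\zeta_i(n)$. Here the $p_i$ are polynomials of degree less than $N$, and the $\zeta_i$ are distinct joint eigenvalues with $|\zeta_i|=e^{c_i\chi}$, $c_i>0$.

First we show that $|F|$ is usually large. Collecting the dominant terms as $\chi(n)\to+\infty$, we get
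\[
F(n)=e^{c\chi(n)}\chi(n)^p\bigl(P(\vartheta(n))+o(1)\bigr).
\]
Here $c>0$, $\vartheta(n)\in\Theta$ is the tuple in (A3), and $P$ is a nonzero trigonometric polynomial on $\Theta$. Since $\Theta$ is connected, the zero set of $P$ has Haar measure zero. By \eqref{folner}, $\vartheta(n)$ equidistributes in $\Theta$ as $|J|,D\to\infty$. So for every $R$,
\begin{equation}\label{large}
\lim_{D\to\infty}\limsup_{|J|\to\infty}\langle\mathbf 1_{\{|F|\le R\}}\rangle_{J,D}=0 .
\end{equation}

Let $\mathcal G$ be the closure of the image of $n\mapsto(\chi(n),\zeta_1(n),\zeta_2(n),\dots)$ in $\R\times\prod_i\C^*$. It is a Lie group. The functions $\chi$, $\zeta_i$ and $F$ extend continuously to it, and $\chi$ is proper. The strip $|\chi|\le1$ contains infinitely many lattice points, so there are nonzero $n$ whose images are arbitrarily close to the identity. By (A1), no $\zeta_i$ is trivial on the identity component of $\mathcal G$. Hence there is a one-parameter subgroup $g_\tau$ with $\zeta_i(g_\tau)=e^{\tau x_i}$, where every $x_i\ne0$, and with $|\chi(g_1)|\le1$.

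For fixed $D$, approximate the elements $g_\tau$, $0\le\tau\le1$, by the images of finitely many $n_0\in\Z^2$ with $|\chi(n_0)|\le2$. By \eqref{folner} and the uniform continuity of $F$ on compact sets,
\begin{equation}\label{smoothing}
\limsup_{|J|\to\infty}\Bigl|\langle\ee(F)\rangle_{J,D}-\Bigl\langle\int_0^1\ee(F(n\,g_\tau))\,d\tau\Bigr\rangle_{J,D}\Bigr|\le\frac4D,
\end{equation}
where $n$ also denotes its image in $\mathcal G$.

The functions $\tau\mapsto F(n\,g_\tau)$ lie in the finite dimensional space $\mathcal V$ of real valued linear combinations of the functions $\tau^pe^{\tau x_i}$, $p<N$. This space contains no nonzero constant. It follows that $\int_0^1\ee(\psi)\,d\tau\to0$ as $\psi\to\infty$ in $\mathcal V$. Indeed, along a subsequence $\psi/\|\psi\|$ converges in $C^2$ to a nonconstant analytic function, and one integrates by parts away from its finitely many critical points. The supremum norm of $\tau\mapsto F(n\,g_\tau)$ is at least $|F(n)|$. So the lemma follows from \eqref{large} and \eqref{smoothing}.
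\end{proof}

\begin{proof}[Proof of Proposition \ref{move}]
By Proposition \ref{vertical} a), there are a coset $Z$ of $T$ and a compact connected set $C\subset E^\chi$, with $0\in C\not\subset\ft$, such that $z+C$ is a compact subset of $W^\chi(z)$ for Haar almost every $z\in Z$. Let $\bar C\subset\bar E$ be the projection of $C$. It is a continuum with more than one point.

\emph{Step 1: growth along the wall.} The direction of $a$ is a limit of directions of lattice points $n$ with $\chi(n)<0$. By (P2) and the Lipschitz property of $G_j$, for almost every $z\in Z$ we have
\[
G_j([sa],z+v)=s\Lambda_j(\nu,a)+o(s)\qquad\text{uniformly in }v\in C .
\]
By dominated convergence,
\[
\epsilon(S)=\sum_j\int_Z\ \sup_{v\in C,\ 0\le s\le S}\bigl|G_j([sa],z+v)-s\Lambda_j(\nu,a)\bigr|\,dz=o(S).
\]
Choose $l_S\to\infty$ with $l_S=o(S)$ and $\epsilon(S)=o(l_S)$.

\emph{Step 2: removing the shear.} This step is needed only when $X\neq0$. For $w\in\bar E$ put $\|w\|_S=\max_{0\le s\le S}|e^{sX}w|$, and let $r_0=\max_{\bar C}|w|>0$. Let $\bar C_S$ be the component of $0$ in $\{w\in\bar C:\|w\|_S\le r_0\}$. As $\bar C$ is a continuum, $\bar C_S$ contains a point with $\|w\|_S=r_0$. So there is $s_S\in[0,S]$ such that the continuum $e^{s_SX}\bar C_S$ lies in the closed ball of radius $r_0$ and meets its boundary. Pass to a sequence $S\to\infty$ along which these continua converge in the Hausdorff metric. The limit $C_\infty$ is a continuum with more than one point.

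For $w\in\bar C_S$, the polynomial $s\mapsto e^{sX}w$ has degree less than $N$ and is bounded by $r_0$ on $[0,S]$. So its derivative is $O(1/S)$ on $[-S,2S]$. In particular $XC_\infty=\{0\}$. Let $J_S\subset[0,S]$ be an interval of length $l_S$ containing $s_S$. Then
\begin{equation}\label{frozen}
e^{sX}w=e^{s_SX}w+o(1)
\end{equation}
uniformly for $w\in\bar C_S$ and for $s$ within bounded distance of $J_S$.

\emph{Step 3: the new measure.} Take a nonatomic measure $\sigma$ on $C_\infty$. Among the subtori $T'\supset T$ such that some coset of $\ft'/\ft$ has positive $\sigma$-measure, choose one of least dimension. Restrict $\sigma$ to such a coset and normalize it. Since $\sigma$ is nonatomic, $T'\ne T$.

Choose measures $\sigma_S$ on $C$ whose projections $\bar\sigma_S$ are carried by $\bar C_S$ and satisfy $(e^{s_SX})_*\bar\sigma_S\to\sigma$. With $\mathrm{Haar}_Z$ the Haar measure on $Z$, put
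\[
\eta_{S,D}=\bigl\langle\rho(n)_*(\mathrm{Haar}_Z*\sigma_S)\bigr\rangle_{J_S,D}.
\]
Let $\eta_D$ be a weak limit point of $\eta_{S,D}$ as $S\to\infty$, and let $\nu'$ be a limit point of $\eta_D$ as $D\to\infty$. The measure $\nu'$ is $T$-invariant by construction and $\Z^2$-invariant by \eqref{folner}.

\emph{Step 4: invariance under $T'$.} Let $m\in\Z^N$ be a character that is trivial on $T$ and nontrivial on $T'$. We have to show that $\hat\nu'(m)=0$. Fix $D$. By \eqref{jordan} and \eqref{frozen}, as $S\to\infty$,
\[
\int\ee(m\cdot\rho(n)v)\,d\sigma_S(v)-\int\ee(m\cdot\rho(n)w)\,d\sigma(w)\longrightarrow0
\]
uniformly over the $n$ that occur in the average. The factor coming from $\mathrm{Haar}_Z$ has modulus one. So the Cauchy--Schwarz inequality and Fatou's lemma give
\[
|\hat\eta_D(m)|^2\le\iint\limsup_{|J|\to\infty}\bigl|\langle\ee(m\cdot\rho(n)(w-w'))\rangle_{J,D}\bigr|\,d\sigma(w)\,d\sigma(w').
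\]
The set
\[
V=\{v\in\ft':m\cdot\rho(n)v=0\text{ for all }n\}
\]
is a rational invariant subspace with $\ft\subset V\subsetneq\ft'$. By the choice of $T'$, every coset of $V/\ft$ has $\sigma$-measure zero. So $w-w'\notin V/\ft$ for almost every pair $(w,w')$, and Lemma \ref{osc} applies to $w-w'$. By dominated convergence, $\hat\eta_D(m)\to0$.

\emph{Step 5: the exponents.} Fix $q\ge1$ and write $J_S=[s_0,s_0+l_S]$. Let $x\in M$ and $t\in[D,2D]$. Cut the path $s\mapsto[sa+tb]$, $s\in J_S$, into steps of length $q$, apply subadditivity, and average over the position of the first cut. Using also the Lipschitz property of $G_j$, we obtain
\begin{multline*}
G_j([(s_0+l_S)a],x)-G_j([s_0a],x)\\
\le\frac1q\int_{J_S}G_j\bigl([qa],\alpha([sa+tb])x\bigr)\,ds+C_0\Bigl(\frac{l_S}q+q+D\Bigr),
\end{multline*}
where $C_0$ depends only on $L$, $a$ and $b$. Average over $t$, and over $x$ with respect to $\mathrm{Haar}_Z*\sigma_S$. By Step 1, the left side becomes at least $l_S\Lambda_j(\nu,a)-2\epsilon(S)$. Divide by $l_S$, and let $S\to\infty$ and then $D\to\infty$. We get
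\[
\Lambda_j(\nu,a)\le\frac1q\int G_j([qa],x)\,d\nu'(x)+\frac{C_0}q .
\]
Now let $q\to\infty$ and use \eqref{Lambda}.
\end{proof}

\section{Assembling the proof}\label{final}

\begin{proof}[Proof of Theorem \ref{measures}]
We prove, by induction on the codimension of the subtorus $T$, that the conclusion holds for every ergodic $T$-invariant measure. The case of the trivial subtorus is the theorem.

If $T=\T^N$, then $\nu=\mu$ and all rays are vertical. Ruelle's inequality and Proposition \ref{vertical} b) give
\[
\En(n)=h_\mu(\alpha(n))\le\En_\mu(n)\le\En(n)
\]
for every $n$. So equality holds in Proposition \ref{vertical} b) for every ray, and $d_\chi(\mu)=d_\chi$. This is the base case.

It follows that $\alpha(n)$ satisfies \eqref{star} whenever $\rho(n)$ is hyperbolic. By Lemma \ref{lower}, together with homogeneity and continuity, every ergodic measure $\nu$ satisfies
\begin{equation}\label{LB}
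\En_\nu(a)\ge\En(a)\qquad\text{for all }a\in\R^2 .
\end{equation}

Now let $T\ne\T^N$, and let $\nu$ be ergodic and $T$-invariant. Suppose that every ray were vertical. For hyperbolic $\rho(n)$, Proposition \ref{vertical} b) would bound $\En_\nu(n)$ by the entropy of $\rho(n)$ on $T$, which is less than $\En(n)$. This contradicts \eqref{LB}. So there is a transverse ray.

Let $\chi$ be any transverse ray and $a\in\ker\chi\setminus\{0\}$. Take $T'$ and $\nu'$ from Proposition \ref{move}. We check that almost every ergodic component of $\nu'$ is $T'$-invariant. Let $\phi\in L^2(\nu')$ be $\Z^2$-invariant, and let $v\in E^{\chi'}\cap\ft'$ for some ray $\chi'$. The quantity
\[
\|\phi(\cdot+v)-\phi\|=\|\phi(\cdot+\rho(n)v)-\phi\|
\]
does not depend on $n$, and it tends to zero when $\rho(n)v\to0$. Such vectors $v$ span $\ft'$. So every invariant function is $T'$-invariant, and hence so are the ergodic components.

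By induction, these components have exactly $u(a)$ exponents that are positive at $a$, with sum $\En(a)$. Therefore
\[
\Lambda_j(\nu,a)\le\En(a)\ \text{ for all }j,\qquad \Lambda_j(\nu,a)<\En(a)\ \text{ for }j<u(a).
\]
Comparing with \eqref{LB}, we see that $\En_\nu(a)=\En(a)$ and that $\nu$ has at least $u(a)$ exponents positive at $a$. By \eqref{dim}, $d_{\chi'}(\nu)=d_{\chi'}$ whenever $\chi'(a)>0$. The same argument applies to $-a$. We have proved:
\begin{quote}
if $\chi$ is transverse, then $\En_\nu=\En$ on $\ker\chi$, and $d_{\chi'}(\nu)=d_{\chi'}$ for every $\chi'$ not proportional to $\chi$.
\end{quote}

By Lemma \ref{rank}, there is a ray $\chi'$ not proportional to $\chi$ with $E^{\chi'}\not\subset\ft$. Since $d_{\chi'}(\nu)=d_{\chi'}$, \eqref{dim} shows that $\chi'$ is transverse. Applying the displayed statement to $\chi'$ as well, we conclude that all rays have full dimension.

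In particular, a ray $\chi''$ is vertical only if $E^{\chi''}\subset\ft$. In that case $\Sigma_{\chi''}(\nu)=\Sigma_{\chi''}$ by Proposition \ref{vertical} b). So only transverse rays contribute to $\En_\nu-\En$. This function is linear on each sector cut out by the transverse walls, and it vanishes on those walls. There are at least two distinct such walls, so each sector is spanned by its two boundary half-lines. Hence $\En_\nu=\En$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The fixed points of a hyperbolic element form a finite nonempty invariant set. After passing to a finite index subgroup and composing $h$ with a translation, we may therefore assume that $\rho$ is linear.

Since $\rho$ has no rank-one factor, there is an open dense set of planes in $\R^k$ such that, for each rational plane in this set, all nonzero lattice points of the plane act ergodically \cite[Section 2.5]{RHW}. Choose such a plane on which no exponent vanishes identically. The restriction of $\rho$ to its lattice points satisfies (A1) and (A2). A further subgroup of finite index satisfies (A3) as well. So we may assume that $k=2$ and that (A1)--(A3) hold.

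Let $A=\rho(n)$ be hyperbolic, and put $f=\alpha(n)$ and $u=u(n)$. For an $f$-invariant measure $\eta$, let $\Lambda_j(\eta)$ be the average of the sum of its $j$ largest exponents. This function of $\eta$ is affine and upper semicontinuous, and it is unchanged when $\eta$ is pushed forward by an element of the action. Its maximizers thus form a nonempty compact convex set invariant under $\Z^2$. This set contains a $\Z^2$-invariant measure, and hence an ergodic one.

By Theorem \ref{measures}, every $f$-invariant measure $\eta$ therefore satisfies
\[
\Lambda_u(\eta)\le\En(n),\qquad \Lambda_{u\pm1}(\eta)<\En(n).
\]
By Lemma \ref{lower}, $\Lambda_u(\eta)=\En(n)$. So every ergodic $f$-invariant measure has $u$ positive exponents with sum $\En(n)$, and $N-u$ negative ones. The same argument for $f^{-1}$ shows that the negative ones have sum $-\En(n)$. By Theorem \ref{criterion}, $f$ is Anosov.

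The theorem of Rodriguez Hertz and Wang \cite[Theorem 1.1]{RHW} now applies. It states that a smooth $\Z^k$ action on a torus, with any smooth structure, is smoothly conjugate to its linearization if it has an Anosov element and the linearization has no rank-one factor. The map $h$ differs from this smooth conjugacy by a topological conjugacy between hyperbolic affine maps, and such a conjugacy is affine \cite{Wa}. So $h$ is a smooth diffeomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{topanosov}]
By a theorem of Hiraide \cite{Hi}, an expansive homeomorphism of $\T^N$ with the shadowing property is topologically conjugate to a hyperbolic automorphism. Every homeomorphism commuting with this automorphism is affine \cite{Wa}. So $\alpha$ is topologically conjugate to a hyperbolic affine action. Its linear part is isomorphic to the action of $\alpha$ on homology, and Theorem \ref{main} applies.
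\end{proof}

\begin{proof}[Proof of Corollary \ref{centralizer}]
Let $A$ be the automorphism. The conjugacy carries the centralizer of $f$ into the group of affine maps commuting with $A$. This group contains only finitely many translations, and its linear parts are units of the number field $\mathbb Q(A)$. If the powers of $f$ have infinite index in the centralizer, there is $f'$ commuting with $f$ such that the two linear parts generate a copy of $\Z^2$. The eigenvalues of a nontrivial element of this copy are the conjugates of a unit of infinite order, so none is a root of unity. Thus the action generated by $f$ and $f'$ has no rank-one factor, and Theorem \ref{main} applies.
\end{proof}

\end{document}
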